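\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem*{notation}{Notation}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The Burau representation at all roots of unity]
{Arithmeticity of the Burau Representation at All Roots of Unity}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that there is an absolute constant $n_0$ such that, for $n\ge n_0$, the image of the braid group on $n$ strands under the Burau representation at \emph{every} root of unity is an arithmetic group. Consequently, the cyclic coverings $y^d=f(x)$ of the projective line have arithmetic monodromy as soon as $f$ has $n_0$ simple roots, whatever the degree $d$. For each $n$, all but finitely many of these Burau images are co-compact lattices of higher rank, and contain no non-trivial unipotent element.
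\end{abstract}

\maketitle

\section{Introduction}

A subgroup of $GL_N(\Z)$ is called \emph{arithmetic} if it has finite index in the integral points of its Zariski closure, and \emph{thin} otherwise. Griffiths and Schmid \cite{GS} asked whether monodromy groups of algebraic families are arithmetic. The classical test case is the following. Fix $d\ge2$ and integers $1\le k_1,\dots,k_n\le d-1$, and let $X_a$ be the smooth projective curve with affine equation
\begin{equation}\label{curve}
y^d=(x-a_1)^{k_1}\cdots(x-a_n)^{k_n},
\end{equation}
where the $a_i\in\C$ are distinct. As $a$ varies, the pure braid group $P_n$ acts on $H^1(X_a,\Z)$.

Deligne and Mostow \cite{DM}, \cite{Mos} found cases in which the image is thin, for instance $n=4$, $d=18$ and all $k_i=1$. A'Campo \cite{AC} proved that it is arithmetic when $d=2$. McMullen \cite[Question 11.1]{Mc} asked for which $(n,d)$ it is arithmetic when all $k_i=1$. Venkataramana proved arithmeticity for $n\ge 2d+1$, first when all $k_i=1$ \cite{V1} and then when all $k_i$ are prime to $d$ \cite{V2}. Menet and Nguyen \cite{MN} extended this to many cases in which a proper partial sum of the $k_i$ is divisible by $d$. When all $k_i=1$, their hypothesis requires $n>d$.

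We show that the number of branch points need not grow with $d$.

\begin{theorem}\label{geometric}
There is an absolute constant $n_0$ with the following property. Let $d\ge 2$ be arbitrary, and suppose that at least $n_0$ of the exponents $k_i$ in \eqref{curve} are equal to $1$. Then the image of $P_n$ in $GL(H^1(X_a,\Z))$ is an arithmetic group.
\end{theorem}

\subsection{The Burau representation at $d$-th roots of unity}

Let $d\ge3$, let $q$ be a primitive $d$-th root of unity, and put
\[A=\Z[q],\qquad E=\Q(q),\qquad K=\Q(q+q^{-1}).\]
Let $L_n$ be the free $A$-module on $r_1,\dots,r_{n-1}$. In the reduced Burau representation, the generators $\sigma_i$ of the braid group $B_n$ act by
\[\sigma_ir_{i-1}=r_{i-1}+qr_i,\qquad \sigma_ir_i=-qr_i,\qquad \sigma_ir_{i+1}=r_{i+1}+r_i,\]
and fix the other $r_j$. Denote the image by $\Gamma_n(d)$. It preserves Squier's Hermitian form \cite{Sq}. This form is non-degenerate unless $d$ divides $n$, in which case its radical is a line fixed by $B_n$. Let $U(L_n)$ be the group of isometries of $L_n$ which act trivially on the radical.

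\subsection{Statement of the main result}

\begin{theorem}\label{main}
There is an absolute constant $n_0$ such that $\Gamma_n(d)$ has finite index in $U(L_n)$ for all $n\ge n_0$ and all $d\ge3$.
\end{theorem}

\begin{remark}
If $d>n$, the form is definite at $q=e^{2\pi i/d}$. Then $U(L_n)$ is a co-compact lattice in a product of groups $U(r,s)$, and has no non-trivial unipotent elements. The proofs in \cite{V1}, \cite{V2} and \cite{MN} work by producing unipotent elements, so for fixed $n$ they apply to only finitely many $d$.
\end{remark}

\begin{remark}
The example above shows that some lower bound on $n$ is needed. The constant $n_0$ can be computed from the proof. It is very large, and we have not tried to estimate it.
\end{remark}

\subsection{Description of the proof}

Fix a large $n$, and consider the Burau matrices of braids on $n$ strands which are the identity outside a small $N\times N$ block. The braids themselves may use all $n$ strands. Call the entries of such matrices \emph{available}. We show that if the coordinates of a short unit vector are polynomials of bounded complexity in available numbers, and satisfy a congruence, then they are in effect available themselves (Proposition \ref{key}). The complexity of the polynomials affects the required size of $n$, but not the size of the resulting block. The step can therefore be repeated indefinitely with $n$ fixed.

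To make a given number available, we must complete it to a unit vector of bounded length. This is a problem about sums of squares. The theorems of Pourchet and Siegel solve it with a number of squares which does not depend on the degree, and this is the source of the uniformity in $d$. We obtain a whole conjugacy class of reflections in a unitary group in $13$ variables. The normal subgroup theorem of Margulis shows that these generate an arithmetic group, and strong approximation then raises the dimension one step at a time.

The use of spare strands as work space, to be erased afterwards, was suggested by reversible and quantum computation; compare \cite{Be}, \cite{CW}, \cite{GiS}. The step which raises the dimension is an anisotropic counterpart of the inductive lemma in \cite[\S3.3]{V1}, and its proof adapts a method of Kneser \cite{Kn}.

\subsection{Organisation of the paper}

Section \ref{alg} lists the results we quote, and Section \ref{unitary} proves a criterion for arithmeticity. The main sections are Sections \ref{burau} and \ref{squares}. Theorems \ref{main} and \ref{geometric} are proved in Sections \ref{proofmain} and \ref{proofgeo}. Section \ref{appl} contains applications.

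\section{Algebraic groups and quadratic forms}\label{alg}

\begin{notation}
In this section and the next, $V$ is a non-degenerate Hermitian space over $E$, with form $(\ ,\ )$. The \emph{norm} of $x$ is $(x,x)$. We view $SU(V)$ as an algebraic group over $K$. If $X\subset V$ is non-degenerate, then $SU(X)$ is embedded in $SU(V)$ as the subgroup acting trivially on $X^\perp$. We say that $V$ has \emph{index at least $r$} at a real place of $K$ if both terms of its signature there are at least $r$. If a subgroup of $U(V)$ preserves a lattice, its determinants are roots of unity in $E$, so its intersection with $SU(V)$ has finite index in it.
\end{notation}

\subsection{Arithmetic groups}

We use the following results.

\emph{Strong approximation} \cite[Theorem 7.12]{PlR}. If $V$ is indefinite at a real place $v_0$, then $SU(V)(K)$ is dense in the adelic points away from $v_0$. Suppose also that $\dim V\geq3$, and let $\nu\in K^*$. Then the same holds for the quadric $(x,x)=\nu$, provided it has points everywhere locally \cite[66:4, 104:3]{OM}.

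\emph{The theorems of Margulis} \cite{Ma}. In an irreducible lattice of real rank at least two, an infinite normal subgroup has finite index. An isomorphism of two such torsion free lattices extends to the ambient adjoint groups, taken modulo their compact factors.

\emph{The congruence subgroup property.} If $V$ has index at least two at some real place, then every arithmetic subgroup of $SU(V)$ contains a congruence subgroup. Here the centrality of the congruence kernel is due to Rapinchuk and Tomanov (see \cite[Chapter 9]{PlR}), and its triviality then follows from \cite{PrR}.

\subsection{Sums of squares}

Pourchet \cite{Po} proved that a polynomial in $\Q[y]$ which is non-negative on $\R$ is a sum of five squares in $\Q[y]$. We also need the following form of a theorem of Siegel.

\begin{lemma}\label{siegel}
There is an integer $m\ge1$, depending on $K$, such that $m^2\nu$ is a sum of four squares in $O_K$ for every totally positive $\nu\in O_K$.
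\end{lemma}

\begin{proof}
By the Hasse--Minkowski theorem, $\nu=\sum x_i^2$ with $x\in K^4$. The vector $x$ lies in a lattice which is maximal among those on which $\sum x_i^2$ is integral. Such lattices form one genus, and hence finitely many isometry classes \cite[\S\S102--103]{OM}. Choose $m$ which multiplies a representative of each class into $O_K^4$.
\end{proof}

\section{Unitary groups}\label{unitary}

\subsection{An inductive step without unipotent elements}

\begin{proposition}\label{glue}
Let $e_1,e_2\in V$ be vectors of non-zero norm which span a non-degenerate plane $P$. Assume that $W=P^\perp$ has index at least $3$ at a real place $v_0$. Put $G=SU(V)$ and $G_i=SU(e_i^\perp)$. If $\Delta\subset G(K)$ preserves a lattice and contains arithmetic subgroups of $G_1$ and $G_2$, then $\Delta$ is an arithmetic subgroup of $G$.
\end{proposition}

\begin{proof}
Let $\cL$ be the lattice, and let $\Lambda\subset G(K)$ and $\Lambda_v\subset G(K_v)$ be the stabilisers of $\cL$ and $\cL_v$. By the congruence subgroup property there are open subgroups $C_v\subset\Lambda_v$, with equality for almost all finite $v$, such that
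\[\Delta_i:=G_i(K)\cap\prod C_v\subset\Delta\qquad(i=1,2).\]
For real $v$ put $C_v=G(K_v)$. For all $v$ put
\[C_{i,v}=C_v\cap G_i(K_v),\qquad \Omega_v=C_{1,v}\,C_{2,v}\,C_{1,v}.\]

Choose a finite set $S$ of places, containing the real, dyadic and ramified ones, such that for $v\notin S$ the following hold: $C_v=\Lambda_v$; the norms of $e_1,e_2$ are units; and $\cL_v$ is unimodular and is the direct sum of $\cL_v\cap W_v$ and the lattice spanned by $e_1,e_2$. Call a vector of $\cL_v$ \emph{primitive} if it is non-zero modulo each prime of $E$ above $v$. For $v\notin S$, a unimodular Hermitian lattice of rank at least $4$ has primitive vectors of every integral norm, and those of a given norm form one orbit of its special unitary group. This is Witt's theorem for unimodular lattices.

For $g\in G$ put $x=ge_1$, and consider the variety
\[Y_g=\{y:\ (y,e_1)=(x,e_1),\ \ (y,e_2)=(e_1,e_2),\ \ (y,y)=(e_1,e_1)\}.\]
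The first two equations determine the $P$-component of $y$. Thus $Y_g$ is a translate of a quadric $\{w\in W:(w,w)=\nu(g)\}$. If $y=be_1=a^{-1}x$ with $a\in G_1$ and $b\in G_2$, then $y\in Y_g$ and $b^{-1}a^{-1}g\in G_1$. Hence an element $g\in C_v$ lies in $\Omega_v$ if and only if the set
\[Y_v^\circ=C_{1,v}\,x\cap C_{2,v}\,e_1\subset Y_g(K_v)\]
is non-empty. Call $g$ \emph{generic} if $\nu(g)\ne0$ and $x,e_1$ span a non-degenerate plane. This is a non-empty Zariski open condition.

\smallskip
\emph{Step 1: local conditions.} If $g$ is generic, then $Y_g(K_{v_0})$ is non-empty because $W$ is indefinite at $v_0$, and it equals $Y^\circ_{v_0}$ by Witt's theorem. So $\Omega_{v_0}$ contains all generic elements.

Let $v\notin S$ and $g\in\Lambda_v$, and suppose that $x$ is not a multiple of $e_1$ modulo any prime above $v$. We claim that $g\in\Omega_v$. Choose $y\in Y_g\cap\cL_v$ with primitive $W$-component. The projections of $x$ and $y$ to $e_1^\perp$ are primitive and have the same norm. So do the projections of $y$ and $e_1$ to $e_2^\perp$. Hence $y\in Y_v^\circ$.

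\smallskip
\emph{Step 2: a generic $g\in G(K)$ which lies in every $\Omega_v$ belongs to $\Delta$.} The projection of $x$ to $e_1^\perp$ and that of $e_1$ to $e_2^\perp$ have non-zero norm. So $Y_g$ is contained in the homogeneous spaces $G_1x$ and $G_2e_1$, and each $Y_v^\circ$ is open in $Y_g(K_v)$. For almost all $v$ these two norms are units, and then $Y_v^\circ=Y_g\cap\cL_v$. By strong approximation for $Y_g$, there is $y\in Y_g(K)$ lying in every $Y_v^\circ$.

By Witt's theorem, $\{a\in G_1:ay=x\}$ has a $K$-point. It is a coset of the special unitary group of $\{x,e_1\}^\perp$, a space which is indefinite at $v_0$, and it meets every $C_{1,v}$. By strong approximation it contains some $a\in\Delta_1$. In the same way $y=be_1$ with $b\in\Delta_2$. Now $b^{-1}a^{-1}g$ lies in $G_1(K)$ and in every $C_v$. Hence $g\in\Delta_1\Delta_2\Delta_1$.

\smallskip
\emph{Step 3: elements near the identity.} By Step 1 the product map $G_1\times G_2\times G_1\to G$ is dominant, and $\Delta_1\times\Delta_2\times\Delta_1$ is Zariski dense in its source. We may therefore choose a point of this set at which the map is submersive, and whose image $\delta_0$ has the following properties: $\delta_0$ is generic; the $W$-component $w_0$ of $x_0=\delta_0e_1$ has non-zero norm; and the $P$-component of $x_0$ is not a multiple of $e_1$. Then $\delta_0$ is an interior point of every $\Omega_v$. Enlarge $S$ so that the norm of $w_0$ is a unit outside $S$.

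Choose a neighbourhood $N$ of $1$ in $\prod_{v\in S,\,v\ne v_0}G(K_v)$ so small that, for $\gamma,\delta\in G(K)\cap N$:
\begin{itemize}
\item $\gamma\delta\delta_0$ is generic, and lies in $\Omega_v$ for all $v\in S$ other than $v_0$;
\item the $P$-components of $x_0$ and $\gamma^{-1}e_1$ are linearly independent.
\end{itemize}
Let $\gamma\in\Lambda\cap N$ and $e'=\gamma^{-1}e_1$. The $P$-components of $x_0$ and $e'$ remain independent modulo the primes above $v\notin S$, except for $v$ in a finite set $T$. For $v\in T$, since $w_0$ has unit norm, some $\delta_v\in SU(W)(K_v)\cap\Lambda_v$ moves $w_0$ to a vector which is not a multiple of the $W$-component of $e'$ modulo any prime above $v$. By strong approximation in $SU(W)$, there is $\delta\in\Delta_1\cap SU(W)\cap N$ congruent to $\delta_v$ modulo $v$ for all $v\in T$.

Since $\delta$ fixes $P$, the vector $\delta x_0$ is not a multiple of $e'$ modulo any prime outside $S$. By Step 1, $g=\gamma\delta\delta_0$ lies in every $\Omega_v$. By Step 2, $g\in\Delta$. Thus $\Lambda\cap N\subset\Delta$.

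\smallskip
\emph{Step 4.} We may take $N=N_\infty\times N_f$, with $N_f$ a compact open subgroup. By strong approximation, $\Lambda\cap N_f$ is dense in the connected group $\prod G(K_v)$, where $v$ runs over the real places other than $v_0$. It is therefore generated by its elements in $N_\infty$. So $\Delta$ contains $\Lambda\cap N_f$, which has finite index in $\Lambda$.
\end{proof}

\subsection{A criterion for arithmeticity}

\begin{corollary}\label{criterion}
Let $\Gamma\subset U(V)$ preserve a lattice, and suppose that its Zariski closure contains $SU(V)$. Suppose that $\Gamma$ contains a non-trivial complex reflection in a vector $r_0$ of non-zero norm. Suppose finally that $\Gamma$ contains an arithmetic subgroup of $SU(X)$, where $X\subset V$ is non-degenerate and has index at least $4$ at some real place. Then $\Gamma$ contains an arithmetic subgroup of $SU(V)$.
\end{corollary}

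\begin{proof}
Suppose $X\neq V$. The norm of the $X$-component of $gr_0$ is a non-constant function of $g\in SU(V)$. Hence there is $r\in\Gamma r_0$ whose components $r'\in X$ and $e_1\in X^\perp$ both have non-zero norm. Let $s\in\Gamma$ be the corresponding reflection in $r$, and put $e_2=se_1$. The space $X'=X\oplus Ee_1$ is non-degenerate, and $e_1,e_2$ span the non-degenerate plane $Ee_1\oplus Er'$. The orthogonal complement of this plane in $X'$ has index at least $3$. The group $\Gamma\cap SU(X')$ contains arithmetic subgroups of $SU(X)$ and $s\,SU(X)s^{-1}$, so it is arithmetic by Proposition \ref{glue}. Replace $X$ by $X'$ and repeat.
\end{proof}

\subsection{Zariski density}

A \emph{chain} for $\Gamma\subset U(V)$ is a spanning set $r_1,\dots,r_l$ of $V$ with the following properties: $(r_1,r_1)\neq0$; $(r_i,r_j)$ is zero for $|i-j|\ge2$ and non-zero for $|i-j|=1$; and $\Gamma$ contains maps $T_i:x\mapsto x-b_i(x,r_i)r_i$ with $b_i\ne0$.

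\begin{lemma}\label{dense}
Suppose that $\Gamma$ preserves a lattice and has a chain. If the Zariski closure of $\Gamma$ contains $SU(X)$ for some non-degenerate $X$ containing $r_1$ and $r_2$, then it contains $SU(V)$.
\end{lemma}

\begin{proof}
An embedding $E\subset\C$ identifies the complexification of $U(V)$ with $GL(V_\C)$. Let $\mathfrak g\subset\mathfrak{sl}(V_\C)$ be the Lie algebra of the closure, and put $\phi_i=(\,\cdot\,,r_i)$. The space $\mathfrak g'=\mathfrak g\oplus\C\,r_1\otimes\phi_1$ contains $r_2\otimes\phi_1$ and $r_1\otimes\phi_2$. For $i\ge3$, $T_i$ fixes $r_1$ and $\phi_1$, and so normalises $\mathfrak g'$. Conjugating successively by $T_3,T_4,\dots$, we find that $\mathfrak g'$ contains all $r_i\otimes\phi_1$ and $r_1\otimes\phi_i$. So $\mathfrak g$ contains the elements of trace zero in $V_\C\otimes\phi_1$ and in $r_1\otimes V_\C^*$. These generate $\mathfrak{sl}(V_\C)$.
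\end{proof}

\begin{lemma}\label{distinct}
Let $\rho,\rho':B\to PGL_l(\C)$ be homomorphisms with Zariski dense image. Suppose that some $\sigma\in B$ acts in them by complex reflections with non-trivial eigenvalues $-\mu$ and $-\mu'$. If $\rho'=\psi\circ\rho$ on a subgroup of finite index, for an algebraic automorphism $\psi$, then $\mu'=\mu^{\pm1}$.
\end{lemma}

\begin{proof}
We may assume that the subgroup is normal. Then the element $\psi(\rho(\sigma))^{-1}\rho'(\sigma)$ centralises its image, and so is trivial. Now compare the eigenvalues of $\sigma$ in the two adjoint representations.
\end{proof}

\section{Properties of the Burau representation}\label{burau}

\subsection{The unreduced representation}

Put
\[\lambda=1-q,\qquad p=\lambda\bar\lambda=-q^{-1}\lambda^2 .\]
On $A^N$, with standard basis $f_1,\dots,f_N$, define
\[\eps(x)=\sum_i x_i,\qquad h(x,y)=\sum_ix_i\bar y_i+\lambda\sum_{i<j}x_i\bar y_j .\]
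(For a related form on the unreduced representation, see \cite{Sa}.) Then $h(x,f_1)=x_1$, and
\begin{align}
h(x,y)&=q\,\overline{h(y,x)}+\lambda\,\eps(x)\overline{\eps(y)},\label{sym}\\
h((x,x'),(y,y'))&=h(x,y)+h(x',y')+\lambda\,\eps(x)\overline{\eps(y')},\label{block}
\end{align}
where in \eqref{block} the coordinates are divided into two consecutive blocks. Let $U_N$ be the group of automorphisms of $A^N$ preserving $h$ and $\eps$. By \eqref{block}, $U_N\times U_M\subset U_{N+M}$. We regard $A^N$ as a submodule of $A^{N+1}$, and $U_N$ as a subgroup of $U_{N+1}$, using the first $N$ coordinates.

A \emph{unit vector} is a vector $a$ with $\eps(a)=h(a,a)=1$. A \emph{root} is a vector $r$ with $\eps(r)=0$ and $h(r,r)=1+q$. A root defines the reflection
\[s_r(x)=x-h(x,r)r,\]
which lies in $U_N$ and is unchanged if $r$ is multiplied by a power of $q$. The braid $\sigma_i$ acts as the reflection in $r_i=f_{i+1}-f_i$. On the coordinates $i$ and $i+1$ this reads
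\begin{equation}\label{moves}
\sigma_i:(x,y)\mapsto(\lambda x+y,\ qx),\qquad \sigma_i^{-1}:(x,y)\mapsto(q^{-1}y,\ x+\bar\lambda y).
\end{equation}
Let $\Gamma_N\subset U_N$ be the image of $B_N$. The submodule $\ker\eps$ is the reduced representation $L_N$, and on it $h/(1+q)$ is the invariant Hermitian form.

Let $v$ be a real place of $K$, at which $q=e^{\pm i\theta_v}$ with $0<\theta_v<\pi$. The Gram matrix of $r_1,\dots,r_{N-1}$ is tridiagonal, and its eigenvalues are
\begin{equation}\label{signature}
1-\frac{\cos(j\pi/N)}{\cos(\theta_v/2)}\qquad(1\le j\le N-1).
\end{equation}
The $j$-th eigenvalue has the sign of $j-N\theta_v/2\pi$.

\subsection{Matrices with small support}

From now on $n$ is fixed. For $N\le n$ put
\[H_N=\Gamma_n\cap U_N .\]
This group contains $\Gamma_N$, and may be larger. We use two operations freely.

First, $\sigma_i$ sends $(0,y)$ to $(y,0)$. So braids can move the zero coordinates of a vector to any positions, without changing the other coordinates or their order.

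Secondly, if $g\in H_N$ and $N\le N'\le n$, then $g$ acting on \emph{any} $N$ consecutive coordinates of $A^{N'}$ is an element of $H_{N'}$. Indeed, $\delta=\sigma_1^{-1}\cdots\sigma_N^{-1}$ sends $f_i$ to $f_{i+1}$ for $i\le N$. Hence $\delta(g\oplus1)\delta^{-1}$ and $1\oplus g$ agree on $f_2,\dots,f_{N+1}$. They are then equal, because $f_1$ is the only $x\in A^{N+1}$ with $\eps(x)=1$ and $h(f_j,x)=0$ for all $j\ge2$.

Define
\[\cE_N=\{h(x,y):\ x,y\in H_Nf_1\}.\]
This is also the set of first coordinates of the vectors in $H_Nf_1$. By \eqref{moves}, every coordinate of such a vector, and so every entry of a matrix in $H_N$, is a power of $q$ times an element of $\cE_N$.

For $2\le k\le n$, let $R_k\subset A$ be the set of sums of at most $k$ terms, each of which is, up to sign, a product of at most $k$ elements of $\cE_k$. The sets $R_k$ increase with $k$, and both $R_k+R_k$ and $R_kR_k$ lie in $R_{k^2}$. By \eqref{moves}, $\cE_2$ contains $0,1,\lambda,q^{-1}$ and $q^{-1}\bar\lambda$. It also contains $(1-(-q)^l)/(1+q)$, the first coordinate of $\sigma_1^lf_2$. Since $1+q=2-\lambda$, we get
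\begin{equation}\label{powers}
q^l\in R_4\qquad\text{for all }l\in\Z .
\end{equation}

\begin{notation}
The sets $\cE_N$ and $R_k$ depend on $n$ and $d$. However, bounds written as $N(k)$, $\kappa(M)$, $n(M,k)$ and so on depend \emph{only} on the displayed arguments. In particular they do not depend on $n$ or $d$. An \emph{absolute} constant depends on nothing. A lower bound on $n$ is always taken large enough for the sets under discussion to be defined.
\end{notation}

\subsection{Adding and multiplying matrix entries}

\begin{lemma}\label{poly}
For each $k$ there is $N=N(k)$ such that $\lambda^5R_k\subset\cE_N$ whenever $n\ge N$.
\end{lemma}

\begin{proof}
We claim that if $a,b\in\cE_N$, then $\cE_{2N}$ contains
\begin{equation}\label{rules}
ab,\qquad a+p(b-1),\qquad q\lambda(a+b-p).
\end{equation}
For the first, take a vector of $H_Nf_1$ with first coordinate $a$, insert $N-1$ zeros after that coordinate, and apply a suitable element of $H_N$. For the others, write $a=h(x,y)$ and $b=h(x',y')$. The vectors $(\lambda,q)=\sigma_1f_1$ and $(q^{-1},\bar\lambda)=\sigma_1^{-1}f_2$ lie in $\Gamma_2f_1$. Inserting zeros and acting on the two blocks, we see that
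\[(\lambda x',qx),\qquad(\lambda y',qy),\qquad(q^{-1}y',\bar\lambda y)\]
lie in $H_{2N}f_1$. By \eqref{block}, the pairings of the first vector with the second and the third are $pb+a-p$ and $q\lambda(a+b)+\lambda^3$. This proves the claim.

Put $\theta=q^{-2}\lambda$, so that $-\theta=q^{-1}\bar\lambda$. Both lie in $\cE_8$. Let $e\in R_k$; in what follows $N$ increases, but stays bounded in terms of $k$. By the first rule, $\theta e$ is a sum of exactly $k$ elements of $\cE_N$, some of which may be zero. Applying the second rule repeatedly, starting from $0$ and from $\lambda$, we obtain $p(\theta e-k)$ and $\lambda-(k-1)p$. Hence
\[a=\theta p(\theta e-k),\qquad b=-\theta(\lambda-(k-1)p)\]
lie in $\cE_N$. Since $\theta\lambda+p=-q\theta p$, we have $a+b-p=\theta^2p(e-q^2)$. The third rule now gives
\[-q^{-4}\lambda^5(e-q^2)\in\cE_N.\]
Apply this with $q^2-q^4e$ in place of $e$.
\end{proof}

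\subsection{Constructing reflections}

The essential point of the next statement is that $\kappa(M)$ does not depend on $k$.

\begin{proposition}\label{key}
For $M\ge2$ there are bounds $\kappa(M)$ and $n(M,k)$ with the following property. Let $n\ge n(M,k)$, and let $a\in A^M$ be a unit vector such that all coordinates of $a-f_M$ lie in $\lambda^7R_k$. Then $(a,-a)\in A^{2M}$ is a root, its reflection lies in $H_{2M}$, and all coordinates of $a$ lie in $R_{\kappa(M)}$.
\end{proposition}

\begin{proof}
We first find a root in $\Gamma_nr_1$ which has $q^Ma$ as a block of consecutive coordinates. Write $a=f_M+\lambda^7b$. By \eqref{powers} and Lemma \ref{poly} there is $N$, depending only on $k$, such that $\cE_N$ contains $q^l\lambda^5b_i$ and $q^l\lambda^6b_i$ for all $i$ and \emph{all} $l\in\Z$.

Start from $r_1=(-1,1)$. Applying the move $(x,0)\mapsto(\lambda x,qx)$ $M$ times gives
\[(-1,\ \lambda,\ \lambda q,\ \dots,\ \lambda q^{M-1},\ q^M).\]
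Let $t_1,\dots,t_M\in\cE_N$. Insert $N-1$ zeros after each entry $\lambda q^{i-1}$, and act on the resulting block by an element of $H_N$, so that the block begins with $\lambda q^{i-1}t_i$. Mark these $M$ entries. By \eqref{moves}, we can move an entry one step to the right at the cost of multiplying it by $q$ and altering the entry which it passes. Move the marked entries to the right, the last one first, until they stand just before the final entry $q^M$. We obtain
\[(*,\dots,*,\ \lambda q^{l_1}t_1,\ \dots,\ \lambda q^{l_M}t_M,\ q^M),\]
where the exponents $l_i$ do not depend on the $t_i$. One more move, on the last two entries, gives
\[(*,\dots,*,\ \lambda q^{l_1}t_1,\ \dots,\ \lambda q^{l_{M-1}}t_{M-1},\ q^M+\lambda^2q^{l_M}t_M,\ *).\]
Take $t_i=q^{M-l_i}\lambda^6b_i$ for $i<M$, and $t_M=q^{M-l_M}\lambda^5b_M$. The displayed block is then $q^Ma$.

Now divide by $q^M$, and insert $M$ zeros on one side or the other of this block. We get two roots
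\[u=(z,a,0,z'),\qquad u'=(z,0,a,z')\]
with the same outer blocks $z,z'$, and with $s_u,s_{u'}\in\Gamma_n$. This uses $MN+M+2$ strands. The vector $u-u'=(0,a,-a,0)$ has coordinate sum zero. So \eqref{block} gives
\[h(u,u-u')=h((a,0),(a,-a))=1-\lambda=q,\]
whence $h(u,u')=1$ and $s_{u'}(u)=u-u'$. Therefore $u-u'$ is a root whose reflection lies in $\Gamma_n$. Moving the leading zeros to the end, we get the same for $r=(a,-a)$. As $s_r\in U_{2M}$, we have $s_r\in H_{2M}$.

Finally, let $\xi=(1,q,\dots,q^{M-1})$. It satisfies
\begin{equation}\label{xi}
h(\xi,y)=\overline{\eps(y)}\qquad(y\in A^M).
\end{equation}
Hence $h((\xi,0),r)=1-\lambda\eps(\xi)=q^M$, and the second block of $s_r(\xi,0)$ is $q^Ma$. Each $a_i$ is thus a sum of $M$ entries of $s_r$, each multiplied by a power of $q$. By \eqref{powers}, it lies in $R_{\kappa(M)}$ for a suitable $\kappa(M)$.
\end{proof}

\section{Sums of squares}\label{squares}

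\begin{notation}
For $z\in A$ write $|z|^2=z\bar z\in O_K$, and write $|z|_v$ for the usual absolute value at a real place $v$ of $K$. Put
\[\tau=1000\,p^4=1000\,q^{-4}\lambda^8,\qquad\omega=1-\tau^2 .\]
Let $I$ be the set of real places at which $\tau\le1$. Thus $0\le\omega\le1$ on $I$, and $\omega<0$ at the other real places. Since $p^4$ is a non-zero algebraic integer, some real place lies outside $I$. The set $I$ may be empty. Put
\[\cB=\{e\in A:\ |e|_v\le1\text{ for all }v\in I\}.\]
\end{notation}

The aim of this section is the following result.

\begin{proposition}\label{all}
There are absolute constants $\kappa_1$ and $n_1$ such that, for all $n\ge n_1$ and $d\ge3$, there is a non-zero $c\in A$ with $c\,\cB\subset R_{\kappa_1}$.
\end{proposition}

\subsection{Unit vectors from a quadratic equation}

\begin{lemma}\label{quadric}
There are bounds $\kappa'(s)$ and $n'(s,k)$ with the following property. Let $n\ge n'(s,k)$. Suppose that $\alpha=\bar\alpha$, that
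\[\alpha(1-\alpha)=\sum_{i=1}^s|y_i|^2+\omega\sum_{i=1}^s|y_i'|^2,\]
and that $\alpha$ and all $y_i,y_i'$ lie in $\tau R_k$. Then they all lie in $R_{\kappa'(s)}$.
\end{lemma}

\begin{proof}
By Lemma \ref{poly}, $\tau^2/\lambda$ is the first coordinate of some $x'\in H_Nf_1$, with $N$ absolute. Then $x=(\lambda x',q)$ lies in $H_{N+1}f_1$. Put $w=x-f_1$. We have $h(x,f_1)=\tau^2$, and $h(f_1,x)=q\tau^2+\lambda$ by \eqref{sym}. Hence
\[\eps(w)=0,\qquad h(w,w)=(1+q)\omega .\]
The coordinates of $w$ lie in $R_l$ for an absolute $l$, and the last of them is $q$. With $r=(-1,1)$, form the vector
\[a=(y_1r,\ \dots,\ y_sr,\ y_1'w,\ \dots,\ y_s'w,\ \alpha,\ 1-\alpha).\]
Its length $M$ depends only on $s$. We have $\eps(a)=1$, and by \eqref{block},
\[h(a,a)=1+(1+q)\Big(\sum|y_i|^2+\omega\sum|y_i'|^2-\alpha(1-\alpha)\Big)=1.\]
The coordinates of $a-f_M$ lie in $\lambda^7R_{k'}$, with $k'$ depending only on $k$. Apply Proposition \ref{key}, and note that $\alpha$, $y_i$ and $qy_i'$ are coordinates of $a$.
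\end{proof}

\subsection{A sequence of multipliers}

Define elements of $O_K$ by the logistic recursion
\[\alpha_0=\tau^2,\qquad\alpha_{j+1}=4\tau^2\alpha_j(1-\alpha_j).\]
(A recursion of this shape governs the iterated conjugates in J\o rgensen's inequality \cite{Jo}.) Then $\alpha_j=4^jc_j$, where
\begin{equation}\label{cj}
c_0=\tau^2,\qquad c_{j+1}=\tau^2(1-\alpha_j)\,c_j .
\end{equation}
Since $\alpha_j\in2A$, we have $\alpha_j\ne1$, and so $c_j\ne0$. At a real place $v\notin I$ we have $\alpha_1<0$ and $\alpha_{j+1}\le4\alpha_j$ for $j\geq1$. Thus
\begin{equation}\label{grow}
|\alpha_j|_v\to\infty\qquad(v\notin I).
\end{equation}

Put $u_j=1-2\tau^2\alpha_j$ and $u_j'=2\tau\alpha_j$. Then
\begin{equation}\label{uj}
u_j^2+\omega u_j'^2=1-\alpha_{j+1},\qquad u_j+\tau u_j'=1 .
\end{equation}
Define $y_0=0$, $y_0'=\tau$ and
\[y_{j+1}=2\tau(u_jy_j-\omega u_j'y_j'),\qquad y_{j+1}'=2\tau(u_j'y_j+u_jy_j').\]
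Since the form $y^2+\omega y'^2$ is multiplicative, induction gives
\begin{equation}\label{yj}
\alpha_j(1-\alpha_j)=y_j^2+\omega y_j'^2 .
\end{equation}

\begin{lemma}\label{base}
There is an absolute $\kappa_0$ such that, for $n$ larger than an absolute constant, $\alpha_j,y_j,y_j'\in R_{\kappa_0}$ for all $j$.
\end{lemma}

\begin{proof}
Choose $\kappa_0\ge\kappa'(1)$ with $\tau,\tau^2\in R_{\kappa_0}$. Suppose the assertion holds for $j$. The recursions show that $\alpha_{j+1},y_{j+1},y'_{j+1}\in\tau R_k$, where $k$ depends only on $\kappa_0$. If $n\ge n'(1,k)$, then \eqref{yj} and Lemma \ref{quadric} give the assertion for $j+1$. This bound on $n$ is the same for every $j$.
\end{proof}

\begin{lemma}\label{cert}
There are an absolute constant $\kappa_1$ and bounds $n''(k)$ with the following property. Let $n\ge n''(k)$ and $j\ge1$, and suppose that
\[\alpha_j^2=|z_1|^2+\dots+|z_{19}|^2+\omega|z'|^2\]
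with $z_1,\dots,z_{19},z'\in\tau R_k$. Then $z_1\in R_{\kappa_1}$.
\end{lemma}

\begin{proof}
Put $\alpha=\alpha_j^2$. By \eqref{uj} and \eqref{yj},
\[1-\alpha=(1-\alpha_j)+\alpha_j(1-\alpha_j)=u_{j-1}^2+y_j^2+\omega(u_{j-1}'^2+y_j'^2).\]
Multiply this by the given expression for $\alpha$, and write $\omega^2|z|^2$ as $|\omega z|^2$. We get an equation as in Lemma \ref{quadric}, with $s=80$. By Lemma \ref{base}, $\alpha$ and the other unknowns lie in $\tau R_{k'}$, with $k'$ depending only on $k$. Hence $z_1u_{j-1}$ and $z_1u'_{j-1}$ lie in $R_{\kappa'(80)}$. Finally, $z_1=z_1u_{j-1}+\tau z_1u'_{j-1}$.
\end{proof}

We now fix the constants. Take $\kappa_1\ge\kappa_0$ as in Lemma \ref{cert}, and write $R=R_{\kappa_1}$. By Lemma \ref{base} there is an absolute $k_2$ such that $\tau R_{k_2}$ contains the three sets
\begin{equation}\label{sets}
\begin{gathered}
\tau^2(1-\alpha_j)(R+R+R+R),\qquad\tau^2(1-\alpha_j)(R+qR),\\
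\tau^2(1-\alpha_j)R+\alpha_lR
\end{gathered}
\end{equation}
for all $j\ge0$ and $l\ge1$. Fix an absolute $n_1\ge n''(k_2)$ for which Lemma \ref{base} holds, and assume $n\ge n_1$. In the rest of this section, Lemma \ref{cert} is used only with $k=k_2$.

\subsection{Induction on the degree}

\begin{lemma}\label{waring}
Let $e\in\Z[t]$ have degree at most $D$. There are $w_1,\dots,w_{14}\in\Z[t]$ of degree at most $D$ such that
\[e(t)e(t^{-1})+\sum_{i=1}^{14} w_i(t)w_i(t^{-1})\]
is a constant.
\end{lemma}

\begin{proof}
Choose an integer $M$ such that $f=M-e(t)e(t^{-1})$ is positive on the unit circle. Substitute $t=(1+iy)/(1-iy)$. Then $(1+y^2)^Df$ is a positive polynomial in $\Q[y]$ of degree at most $2D$. By Pourchet's theorem it equals $g_1^2+\dots+g_5^2$, with $g_l\in\Q[y]$ of degree at most $D$. Since
\[\frac1{1-iy}=\frac{t+1}2,\qquad\frac y{1-iy}=\frac{t-1}{2i},\]
each $g_l(y)/(1-iy)^D$ is a polynomial in $t$ over $\Q(i)$ of degree at most $D$. On the unit circle, $f$ is the sum of their squared absolute values. Separate the coefficients of these five polynomials into real and imaginary parts. As $f$ has rational coefficients, we get $f=\sum_{l=1}^{10}P_l(t)P_l(t^{-1})$, with $P_l\in\Q[t]$ of degree at most $D$.

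Let $m$ be a common denominator of the $P_l$. Then
\[m^2M=e(t)e(t^{-1})+(m^2-1)\,e(t)e(t^{-1})+\sum_{l=1}^{10}mP_l(t)\cdot mP_l(t^{-1}),\]
and $m^2-1$ is a sum of four squares in $\Z$.
\end{proof}

\begin{lemma}\label{each}
For each $e\in A$, we have $c_je\in R$ for all sufficiently large $j$.
\end{lemma}

\begin{proof}
We first show by induction on $j$ that
\begin{equation}\label{integers}
mc_j\in R\qquad\text{for all }m\in\Z\text{ with }|m|\le4^j .
\end{equation}
This is clear for $j=0$. An integer $m$ with $|m|\le4^{j+1}$ is a sum of four integers of absolute value at most $4^j$. By \eqref{cj} and \eqref{sets}, $mc_{j+1}\in\tau R_{k_2}$ for every such $m$. Write $16^{j+1}=m^2+m_1^2+\dots+m_4^2$, so that $|m_i|\le4^{j+1}$, and multiply by $c_{j+1}^2$. Lemma \ref{cert} gives $mc_{j+1}\in R$.

We now prove the lemma for $e(q)$, where $e\in\Z[t]$, by induction on the degree $D$ of $e$. The case $D=0$ is \eqref{integers}. Let $D\ge1$. Any $w\in\Z[t]$ of degree at most $D$ is of the form $w'+tw''$, with $w'$ and $w''$ of smaller degree. By induction, \eqref{cj} and \eqref{sets}, we have $c_jw(q)\in\tau R_{k_2}$ for large $j$. Take $w_i$ as in Lemma \ref{waring}. For large $j$, the four squares theorem gives integers $m_i$ with $|m_i|\le4^j$ and
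\[16^j=|e(q)|^2+\sum_{i=1}^{14}|w_i(q)|^2+\sum_{i=1}^4m_i^2 .\]
Multiply by $c_j^2$ and apply Lemma \ref{cert}.
\end{proof}

\subsection{Induction on the height}

It remains to find one value of $j$ which works for all of $\cB$. For $e\in A$, let $\|e\|$ be the maximum of $|e|_v$ over the real places $v\notin I$. Only finitely many elements of $\cB$ satisfy a given bound on $\|e\|$. The constants chosen in the following proof may depend on $d$; they do not affect the bound on $n$.

\begin{proof}[Proof of Proposition \ref{all}]
We claim that there are $B\ge1$ and a positive integer $M_0$ such that every $e\in\cB$ satisfies an equation
\begin{equation}\label{complete}
M_0=|e|^2+|w_1|^2+\dots+|w_8|^2+\omega|w'|^2
\end{equation}
in $A$, in which each $w\in\{e,w_1,\dots,w_8,w'\}$ obeys
\begin{equation}\label{bounds}
|w|_v\le B\quad(v\in I),\qquad\|w\|\le B(1+\|e\|).
\end{equation}
Indeed, $A$ is a lattice in $\prod_v\C$. Let $\rho$ be its covering radius for the maximum norm. Choose $z\in A$ such that $|z|_v\le\rho$ for $v\in I$, and
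\[0\le|z|_v-|e|_v\,|\omega|_v^{-1/2}\le2\rho\qquad(v\notin I).\]
Fix an integer $M>1+\rho^2$. Then $\nu=M-|e|^2-\omega|z|^2$ is totally positive. With $m$ as in Lemma \ref{siegel}, we have
\[m^2M=|e|^2+(m^2-1)|e|^2+m^2\nu+\omega|mz|^2 .\]
Writing $m^2-1$ and $m^2\nu$ as sums of four squares gives \eqref{complete}. At each real place, each of the latter squares is at most $m^2\nu$. This gives \eqref{bounds}, and proves the claim.

By \eqref{grow}, we can fix $l\ge1$ such that $|\alpha_l|_v\ge2B$ for all $v\notin I$. Since $I$ omits a place, every coset of $\alpha_lA$ in $A$ is dense in $\prod_{v\in I}\C$. By compactness there is a finite set $F\subset A$ such that every $w\in A$ with $|w|_v\le B$ on $I$ can be written
\begin{equation}\label{digit}
w=w^\flat+\alpha_lw^\sharp,\qquad w^\flat\in F,\quad w^\sharp\in\cB .
\end{equation}
If $w$ obeys \eqref{bounds}, then $\|w^\sharp\|\le\frac12\|e\|+C$, with $C$ independent of $e$.

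By Lemma \ref{each}, we can fix $j\ge1$ such that $16^j\ge M_0$, $c_{j-1}F\subset R$, and $c_je\in R$ for the finitely many $e\in\cB$ with $\|e\|\le2C$. We prove that $c_je\in R$ for all $e\in\cB$, by induction on $\|e\|$.

Let $\|e\|>2C$. For each $w$ occurring in \eqref{complete}, including $e$ itself, we have $\|w^\sharp\|<\|e\|$, and so $c_jw^\sharp\in R$. By \eqref{cj}, \eqref{digit} and \eqref{sets},
\[c_jw=\tau^2(1-\alpha_{j-1})\,c_{j-1}w^\flat+\alpha_l\,c_jw^\sharp\ \in\ \tau R_{k_2}.\]
Write $16^j-M_0=m_1^2+\dots+m_4^2$. We saw in the proof of \eqref{integers} that $c_jm_i\in\tau R_{k_2}$. Add this equation to \eqref{complete} and multiply by $c_j^2$. Lemma \ref{cert} gives $c_je\in R$. So the proposition holds with $c=c_j$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofmain}

Let $n\ge\max(53,\ n_1,\ n(13,\kappa_1))$, with the notation of Propositions \ref{key} and \ref{all}. If $d\le26$, then $n\ge2d+1$, and the result is the main theorem of \cite{V1}. We therefore assume that $d>26$.

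There is a real place $v_0$ with $2\pi/3<\theta_{v_0}<\pi$: take $\theta_{v_0}=2\pi k/d$, where $k$ is $(d-1)/2$, $d/2-1$ or $d/2-2$ according as $d$ is odd, $0$ modulo $4$, or $2$ modulo $4$. By \eqref{signature}, $L_{12}$ has index at least $4$ at $v_0$. At a place $v\in I$ we have $p<1/5<2-2\cos(2\pi/13)$, so $L_{13}$ is definite there.

\subsection{Density}

For $N\ge3$, let $V_N$ be the quotient of $L_N\otimes E$ by its radical. The reflections $\sigma_1,\sigma_2$ act irreducibly on the non-degenerate plane $V_3$. Their images in $PGL_2(\C)$ have order greater than $5$ and do not commute. By the classification of algebraic subgroups of $PGL_2$, they generate a Zariski dense subgroup. Lemma \ref{dense} now shows that the Zariski closure of the image of $B_N$ contains $SU(V_N)$, for every $N\geq3$.

It follows that every subgroup of finite index in $\Gamma_{13}\cap SU(V_{13})$ is dense in the compact group
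\[G_I=\prod_{v\in I}SU(V_{13})(K_v).\]
Indeed, its closure maps onto each factor. If the closure were proper, Goursat's lemma for Lie algebras would give an isomorphism between the adjoint groups at two places, compatible with the subgroup. This contradicts Lemma \ref{distinct}, applied to $\sigma_1$.

\subsection{A conjugacy class of reflections}

Take $c$ as in Proposition \ref{all}, and put
\[\Lambda=\{g\in U_{13}:\ \det g=1,\ \ g\equiv1\bmod\lambda^7c\}.\]
By \eqref{xi}, $U_{13}$ fixes $\xi=(1,q,\dots,q^{12})$, and $E^{13}=V_{13}\oplus E\xi$. So $\Lambda$ is an arithmetic subgroup of $SU(V_{13})$.

\begin{lemma}\label{class}
For every $a\in\Lambda f_{13}$, the reflection in $(a,-a)$ lies in $\Gamma_n$.
\end{lemma}

\begin{proof}
Let $a=gf_{13}$. By density, we can choose $\gamma\in\Gamma_{13}\cap\Lambda$ with $\gamma^{-1}g$ arbitrarily close to $1$ in $G_I$. For a good enough choice, $a'=\gamma^{-1}a$ is a unit vector such that the coordinates of $a'-f_{13}$ lie in $\lambda^7c\,\cB$. By Proposition \ref{all} they lie in $\lambda^7R_{\kappa_1}$. By Proposition \ref{key}, the reflection in $(a',-a')$ lies in $\Gamma_n$. Conjugate it by $\gamma\oplus\gamma\in\Gamma_{26}$.
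\end{proof}

\subsection{An arithmetic group in thirteen variables}

Consider
\[X=\{(x,-x):\ x\in E^{13}\}\subset L_n\otimes E,\]
on which $g\in\Lambda$ acts by $g\oplus g$. By \eqref{block},
\[h((x,-x),(y,-y))=2h(x,y)-\lambda\,\eps(x)\overline{\eps(y)} .\]
Put $e_1=(\xi,-\xi)$. By \eqref{xi}, $h(e_1,(y,-y))=(1+q^{13})\overline{\eps(y)}$. Since $q^{26}\ne1$, the vector $e_1$ has non-zero norm, and its orthogonal complement in $X$ is $V_{13}$ with the form doubled. In particular $X$ is non-degenerate.

Let $s$ be the reflection of $X$ in $r=(f_{13},-f_{13})$, and put
\[e_2=se_1=e_1-(1+q^{13})r .\]
If $\eps(x)=0$, then $h(x,f_{13})=qx_{13}$. Hence the orthogonal complement of $\{e_1,e_2\}$ in $X$ is $V_{12}$ with the form doubled. It is non-degenerate, and has index at least $4$ at $v_0$. By Proposition \ref{glue}, the groups $\Lambda$ and $s\Lambda s^{-1}$ generate an arithmetic subgroup of $SU(X)$. So $\langle\Lambda,s\rangle$ is an arithmetic subgroup of $U(X)$.

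The $\Lambda$-conjugates of $s$ generate an infinite normal subgroup of $\langle\Lambda,s\rangle$, which has finite index by the theorem of Margulis. By Lemma \ref{class}, these conjugates, extended by the identity on $X^\perp$, lie in $\Gamma_n(d)$. Therefore $\Gamma_n(d)$ contains an arithmetic subgroup of $SU(X)$.

\subsection{Conclusion}

The space $X$ embeds in $V_n$. By Corollary \ref{criterion}, the image of $B_n$ in $U(V_n)$ contains an arithmetic subgroup of $SU(V_n)$. This proves the theorem if $d\nmid n$. If $d\mid n$, the kernel of $U(L_n)\to U(V_n)$ consists of the integral points of the unipotent radical. By \cite[\S4.4]{V1}, $\Gamma_n(d)$ contains a subgroup of finite index in this kernel. The theorem follows in this case too. \qed

\section{Cyclic coverings and the proof of Theorem \ref{geometric}}\label{proofgeo}

Increase $n_0$ by one, so that Theorem \ref{main} holds from $n_0-1\geq53$ on. Order the points so that $k_1=\dots=k_{n_0}=1$. The monodromy action extends to the group $B$ of braids which preserve the exponents. This group contains $B_{n_0}$, and contains $P_n$ with finite index. Under the deck group,
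\[H^1(X_a,\Q)=\bigoplus_{e\mid d,\ e\ge2}M_e,\]
where a generator acts on $M_e$ with primitive $e$-th roots of unity as eigenvalues. Let $\rho_e$ be the action of $B$ on $M_e$.

\subsection{A single factor}

The space $M_2$ is the cohomology of the hyperelliptic curve $y^2=\prod_{k_i\text{ odd}}(x-a_i)$. So $\rho_2(B)$ is an arithmetic subgroup of $G_2=Sp(M_2)$, by \cite{AC}.

For $e\ge3$ we use the standard description of $M_e$; see \cite{DM}, \cite{Mc} and \cite[\S2]{MN}. It is a non-degenerate Hermitian space over the $e$-th cyclotomic field, and the points $a_i$ with $e\mid k_i$ play no role in it. The arcs joining consecutive remaining points give a chain, in the sense of Section \ref{unitary}, whose maps $T_i$ are the full twists about these arcs. For $i<n_0$ the braid $\sigma_i$ acts by a reflection in the $i$-th vector of the chain, as in the Burau representation.

Choose $m\in\{n_0-1,n_0\}$ not divisible by $e$. The first $m-1$ vectors of the chain span a non-degenerate subspace $X\simeq V_m$, and $B_m$ acts trivially on $X^\perp$. By Theorem \ref{main}, $\rho_e(B)$ contains an arithmetic subgroup of $SU(X)$. For every $e\geq 3$ there is a real place with $\pi/3\le\theta_v<\pi$, and by \eqref{signature} the space $X$ has index at least $4$ there. By Lemma \ref{dense} and Corollary \ref{criterion}, $\rho_e(B)$ contains an arithmetic subgroup of $G_e=SU(M_e)$.

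\subsection{The product}

We argue as in the lemma on products in \cite[\S2]{V1}. Choose $B'\subset B$ of finite index such that each $\Lambda_e=\rho_e(B')$ is a torsion free arithmetic subgroup of $G_e$. All these groups have real rank at least two. Let $N_e$ be the kernel of $\rho_e$ on $B'$.

Let $f\ne e$, and suppose that $\rho_e(N_f)$ is trivial. Then $\Lambda_f$ maps onto $\Lambda_e$. By the theorems of Margulis this map is an isomorphism, and it identifies a simple factor of the adjoint group of $G_f$ over $\R$ with one of $G_e$. If $e$ or $f$ is $2$, these factors have different types. Otherwise Lemma \ref{distinct}, applied to $\sigma_1$, gives $e=f$. In both cases we have a contradiction.

So $\rho_e(N_f)$ has finite index in $\Lambda_e$ for every $f\ne e$. An iterated commutator of these normal subgroups again has finite index, and lies in $\rho_e(\bigcap_{f\ne e}N_f)$. Hence the image of $B'$ in $\prod\Lambda_e$ contains a subgroup of finite index in each factor. This proves Theorem \ref{geometric}. It also shows that the monodromy group is commensurable with the integral points of $\prod G_e$. \qed

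\section{Applications}\label{appl}

\subsection{Co-compact quotients of a fixed braid group}

\begin{corollary}
Fix $n\ge n_0$. For every $d>n$, the group $\Gamma_n(d)$ is a co-compact irreducible arithmetic lattice of real rank at least two. These quotients of $B_n$ fall into infinitely many commensurability classes.
\end{corollary}

\begin{proof}
By \eqref{signature}, the form is definite where $\theta_v=2\pi/d$, so it is anisotropic over $E$. It has index at least $4$ at $v_0$. Now apply Theorem \ref{main}. The field $K$ is a commensurability invariant, and its degree tends to infinity with $d$.
\end{proof}

\subsection{Hypergeometric groups of fixed rank}

Let $c$ and $n$ be prime to $d$. Consider the hypergeometric equation of order $n-1$ with parameters
\begin{align*}
\alpha&=\Big(\frac cd+\frac1n,\ \dots,\ \frac cd+\frac{n-1}n\Big),\\
\beta&=\Big(\frac cd+\frac1{n-1},\ \dots,\ \frac cd+\frac{n-2}{n-1},\ 1\Big).
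\end{align*}
Its monodromy group is conjugate to $\Gamma_n(d)$, by \cite[\S8.2]{V1}, where arithmeticity is deduced for $n\ge2d+1$. Theorem \ref{main} removes the dependence on $d$.

\begin{corollary}
If $n\ge n_0$, this hypergeometric group is arithmetic for every $d\ge3$ prime to $n$. In particular, in each sufficiently large rank there are infinitely many pairwise incommensurable hypergeometric groups which are co-compact arithmetic lattices of higher rank.
\end{corollary}

\begin{thebibliography}{Mos}

\bibitem[AC]{AC} N. A'Campo, \emph{Tresses, monodromie et le groupe symplectique}, Comment. Math. Helv. 54 (1979), 318--327.

\bibitem[Be]{Be} C. H. Bennett, \emph{Logical reversibility of computation}, IBM J. Res. Develop. 17 (1973), 525--532.

\bibitem[CW]{CW} A. M. Childs and N. Wiebe, \emph{Hamiltonian simulation using linear combinations of unitary operations}, Quantum Inf. Comput. 12 (2012), 901--924.

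\bibitem[DM]{DM} P. Deligne and G. D. Mostow, \emph{Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IH\'ES 63 (1986), 5--89.

\bibitem[GiS]{GiS} B. Giles and P. Selinger, \emph{Exact synthesis of multiqubit Clifford+$T$ circuits}, Phys. Rev. A 87 (2013), 032332.

\bibitem[GS]{GS} P. Griffiths and W. Schmid, \emph{Recent developments in Hodge theory}, in Discrete Subgroups of Lie Groups and Applications to Moduli, Oxford Univ. Press, 1975, 31--127.

\bibitem[Jo]{Jo} T. J\o rgensen, \emph{On discrete groups of M\"obius transformations}, Amer. J. Math. 98 (1976), 739--749.

\bibitem[Kn]{Kn} M. Kneser, \emph{Normalteiler ganzzahliger Spingruppen}, J. Reine Angew. Math. 311/312 (1979), 191--214.

\bibitem[Ma]{Ma} G. A. Margulis, \emph{Discrete Subgroups of Semisimple Lie Groups}, Springer, 1991.

\bibitem[Mc]{Mc} C. T. McMullen, \emph{Braid groups and Hodge theory}, Math. Ann. 355 (2013), 893--946.

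\bibitem[MN]{MN} G. Menet and D.-M. Nguyen, \emph{Representations of braid groups via cyclic covers of the sphere: Zariski closure and arithmeticity}, arXiv:2310.10401.

\bibitem[Mos]{Mos} G. D. Mostow, \emph{Generalized Picard lattices arising from half-integral conditions}, Publ. Math. IH\'ES 63 (1986), 91--106.

\bibitem[OM]{OM} O. T. O'Meara, \emph{Introduction to Quadratic Forms}, Springer, 1963.

\bibitem[PlR]{PlR} V. Platonov and A. Rapinchuk, \emph{Algebraic Groups and Number Theory}, Academic Press, 1994.

\bibitem[Po]{Po} Y. Pourchet, \emph{Sur la repr\'esentation en somme de carr\'es des polyn\^omes \`a une ind\'etermin\'ee sur un corps de nombres alg\'ebriques}, Acta Arith. 19 (1971), 89--104.

\bibitem[PrR]{PrR} G. Prasad and A. S. Rapinchuk, \emph{Computation of the metaplectic kernel}, Publ. Math. IH\'ES 84 (1996), 91--187.

\bibitem[Sa]{Sa} N. Salter, \emph{Linear-central filtrations and the image of the Burau representation}, Geom. Dedicata 211 (2021), 145--163.

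\bibitem[Sq]{Sq} C. Squier, \emph{The Burau representation is unitary}, Proc. Amer. Math. Soc. 90 (1984), 199--202.

\bibitem[V1]{V1} T. N. Venkataramana, \emph{Image of the Burau representation at $d$-th roots of unity}, Ann. of Math. 179 (2014), 1041--1083.

\bibitem[V2]{V2} T. N. Venkataramana, \emph{Monodromy of cyclic coverings of the projective line}, Invent. Math. 197 (2014), 1--45.

\end{thebibliography}

\end{document}
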